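\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.7cm,right=2.7cm,top=3cm,bottom=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\parindent 0pc
\parskip 6pt

\title[Rigidity results in the critical dimensions]{Rigidity results for stable and monotone solutions of the anisotropic Allen--Cahn equation in the critical dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every smooth Finsler norm, bounded stable solutions of the anisotropic Allen--Cahn equation in $\R^3$ are one-dimensional. No bound on the energy and no closeness to the Euclidean norm are required. We deduce the anisotropic De Giorgi conjecture in $\R^4$, with no assumption on the limits at infinity. Both dimensions are optimal.
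\end{abstract}

\maketitle

\section{Introduction}

We study bounded weak solutions $u\in C^1(\R^N)$ of the anisotropic Allen--Cahn equation
\begin{equation}\label{eq}
-\dv\big(H(\nabla u)\nabla H(\nabla u)\big)=u-u^3\quad\text{in }\R^N.
\end{equation}
The function $H\in C^\infty(\R^N\setminus\{0\})$ is a Finsler norm, that is:
\begin{itemize}
\item[(i)] $H(\xi)>0$ for $\xi\ne0$;
\item[(ii)] $H(t\xi)=|t|H(\xi)$ for $t\in\R$;
\item[(iii)] $D^2H(\xi)$ is positive definite on $\xi^\perp$ for $\xi\neq0$.
\end{itemize}
We put $\Phi:=H^2/2$. Its Hessian is bounded and uniformly positive definite away from the origin. Given $u$, we let $A:=D^2\Phi(\nabla u)$ where $\nabla u\ne0$. On the critical set, $A$ is any bounded, measurable, uniformly positive definite symmetric matrix.

\begin{defn}
A solution $u$ is stable if, for some such choice of $A$,
\begin{equation}\label{stab}
\int_{\R^N}\langle A\nabla\varphi,\nabla\varphi\rangle+(3u^2-1)\varphi^2\ge0\qquad\forall\varphi\in C^1_c(\R^N).
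\end{equation}
\end{defn}

When the critical set is negligible, \eqref{stab} says that the second variation of the energy is nonnegative.

Sciunzi and Vuono \cite{SV} proved, for a class of equations containing \eqref{eq}, that stable solutions in $\R^2$ and monotone solutions in $\R^3$ are one-dimensional. In the opposite direction, Lu, Wang, Wei and Wu \cite{LWWW} constructed, for suitable norms, stable solutions in $\R^4$ and monotone solutions in $\R^5$ that are not one-dimensional. One dimension was thus left open in each problem. We settle both.

Our main result is the following.

\begin{thm}\label{T3}
Let $N=3$ and let $u$ be a bounded stable solution of \eqref{eq}. Then either $u\equiv\pm1$, or there are $e\in S^{N-1}$ and $a\in\R$ such that
\begin{equation}\label{1d}
u(x)=\tanh\Big(\frac{e\cdot x-a}{\sqrt2\,H(e)}\Big).
\end{equation}
\end{thm}

The second result concerns monotone solutions.

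\begin{thm}\label{T4}
Let $N=4$ and let $u$ be a bounded solution of \eqref{eq} with $\partial_{x_4}u>0$. Then $u$ has the form \eqref{1d}.
\end{thm}

\begin{rem}
Chen, Lan and Liu \cite{CLL} obtained the conclusion of Theorem \ref{T4} under the further assumption that $u\to\pm1$ as $x_4\to\pm\infty$, and left the general case open. We show that this assumption is automatically satisfied, and then apply their theorem. The proof of Theorem \ref{T3} does not use \cite{CLL}.
\end{rem}

The proof of Theorem \ref{T3} counts the places where $\{u=0\}$ is not flat. Starting from finitely many such places at scale $r$, stability forces the amount of curvature within distance $R$ to grow like a power of $R/r$ (Proposition \ref{growth}). Where two layers are close, their separation is almost a positive Jacobi field. A minimum principle for it shows that this curvature is controlled by the number of non-flat places where the layers are well separated, and that the more distant of these have smaller scale (Proposition \ref{flux}). Since no scale is smaller than $1$, iteration produces more such places than can fit in $\R^3$.

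For the Euclidean norm, the question goes back to De Giorgi \cite{DG}. It was answered for $N=2,3$ in \cite{GG,AC}, and for $N\le8$ under the limit assumption in \cite{Sa}. The answer is negative for $N\ge9$ \cite{PKW}. The approach of \cite{SV} rests on the Poincar\'e type formula of \cite{SZ,FSV}. The Euclidean cases of Theorems \ref{T3} and \ref{T4} were proved recently in \cite{CFFFS,LLW}, following \cite{CFFS}, and the preprint \cite{OA} treats stable solutions in $\R^7$ and monotone solutions in $\R^8$. The argument of \cite{LLW} uses the estimates of \cite{WW}, the flatness of complete stable minimal surfaces, and a stability inequality on $\{u=0\}$ with a sufficiently good constant. These tools are not available for a general norm, and we use none of them.

Several ingredients come from earlier work. The functions $z$ and $p$ of Section \ref{s2} appear, in the Euclidean case, in \cite{LLW}. Combining the Gauss--Bonnet formula with logarithmic cutoffs goes back to \cite{Po} and is central in \cite{CFFS,LLW}. The use of the separation of two sheets as a Jacobi field is classical; see \cite{CM} for phase transitions and \cite{DHW} for anisotropic surfaces. The averaged height in Section \ref{s5} is inspired by \cite{Wa}.

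\section{Notation and preliminary results}\label{s2}

We write $B_r(x)$ for balls, $B'_r$ for planar discs, and $N_r(E)$ for the closed $r$-neighbourhood of $E$. A set is $r$-separated if its points have mutual distance at least $r$. Subscripts on $u$ and $z$ denote partial derivatives. Unless otherwise stated, $c$ and $C$ depend only on $H$ and on the bounds for $A$.

A bounded solution satisfies $|u|\le1$ by the maximum principle, and it belongs to $W^{2,2}_{loc}\cap W^{1,\infty}$. By \cite[Theorem 1.1]{CFV} it satisfies Modica's inequality $H(\nabla u)\le(1-u^2)/\sqrt2$. So, unless $u\equiv\pm1$, we have $|u|<1$ and we may set
\[
q(t):=\tanh(t/\sqrt2),\qquad u=q(z),\qquad g:=q'(z),\qquad p:=1-H(\nabla z)^2\in[0,1].
\]
Note that $|\nabla\log g|\le C$. Using $A\nabla z=D\Phi(\nabla z)$, a direct computation gives, in the weak sense,
\begin{gather}
\dv D\Phi(\nabla z)=-\sqrt2\,up,\label{ez}\\
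\dv(A\nabla u_i)=(3u^2-1)u_i,\qquad \dv(A\nabla g)=(3u^2-1)g+\sqrt2\,g^2p,\label{eg}\\
\dv(g^2A\nabla z_i)=-\sqrt2\,g^3p\,z_i,\label{ezi}\\
\dv(g^2A\nabla p)=2\sqrt2\,g^3p(1-p)-2g^2\operatorname{tr}\big((AD^2z)^2\big).\label{ep}
\end{gather}
By \eqref{ezi}, $\nabla z$ is uniformly H\"older continuous. By Schauder theory, $z$ is smooth, with uniform bounds on its derivatives, where $p\le3/4$.

We use freely the Harnack and weak Harnack inequalities \cite[Chapter 8]{GT}. Iterating Caccioppoli's inequality gives the standard decay estimate
\begin{equation}\label{decay}
v\ge0,\quad \dv(A\nabla v)\ge v/2\ \text{ in }B_R(x)\quad\Longrightarrow\quad v(x)\le Ce^{-cR}\sup_{B_R(x)}v.
\end{equation}

\begin{lem}\label{local}
Let $N=3$, $|u|<1$ and $\Sigma:=\{u=0\}$.
\begin{itemize}
\item[(i)] There is $\e_0>0$ such that $p(x)\le\e_0$ implies $p+|\nabla p|+|D^2z|^2\le Cp(x)$ in $B_{10}(x)$. In particular $p(x')\le Cp(x)$ whenever $|x-x'|\le1$.
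\item[(ii)] $g\le Ce^{-c\dist(\cdot,\Sigma)}$.
\item[(iii)] If $u$ is stable, then for compactly supported Lipschitz $\varphi$
\begin{equation}\label{poinc}
\int g^2\big(gp+|D^2z|^2\big)\varphi^2\le C\int g^2|\nabla\varphi|^2.
\end{equation}
\end{itemize}
\end{lem}

\begin{proof}
(i) By \eqref{ep} and the weak Harnack inequality, $\|p\|_{L^2(B_{50}(x))}\le Cp(x)$. For $\e_0$ small, H\"older continuity gives $p\le1/2$ in $B_{40}(x)$, so the coefficients are smooth there. Testing \eqref{ep} with a cutoff and integrating by parts twice gives $\int_{B_{30}(x)}|D^2z|^2\le Cp(x)$. Since $\|p\|_{L^4}^2\le\|p\|_{L^2}$, the $W^{2,4}$ estimate for \eqref{ezi} gives $|D^2z|^2\le Cp(x)$ in $B_{20}(x)$. Interior estimates for \eqref{ep} now bound $p$ and $\nabla p$. The last assertion is trivial if $p(x)>\e_0$.

(ii) Suppose $u>0$ in $B_R(x)$. Testing $\dv(A\nabla u)=-u(1-u^2)$ with $\varphi^2/u$ gives $\int_{B_{R/2}(x)}(1-u^2)\le CR$. Since $\dv(A\nabla(1-u))=u(1+u)(1-u)\ge0$, we get $1-u\le CR^{-2}$ in $B_{R/4}(x)$. For large $R$ we can then apply \eqref{decay} to $1-u$. The case $u<0$ is symmetric.

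(iii) Insert $g\varphi$ in \eqref{stab} and use \eqref{eg} to bound $\int g^3p\varphi^2$. Then test \eqref{ezi} with $z_i\varphi^2$.
\end{proof}

We also need a consequence of the gradient potential estimates of \cite{DM}.

\begin{lem}\label{pot}
Let $\phi\in C^\infty(\R^2)$ have positive definite Hessian. Let $h\in C^2(B'_r)$ satisfy $|\nabla h|\le1$ and $\dv D\phi(\nabla h)=f$. Then, for $t\le r/2$,
\[
\osc_{B'_t}\nabla h\le C(t/r)^{1/2}\|D^2h\|_{L^2}+C\|f\|_{L^1}^{1/2}\|f\|_{L^\infty}^{1/2}.
\]
\end{lem}

\begin{proof}
We modify $\phi$ outside the unit disc so that it is uniformly convex with bounded second and third derivatives. Fix a centre in $B'_{r/2}$, and let $E(s)$ be the mean oscillation of $\nabla h$ on the disc of radius $s$ about it. Let $h_0$ solve the homogeneous equation in that disc, with the boundary values of $h$. The mean of $|\nabla h-\nabla h_0|$ is at most $Cs^{-1}\int|f|$, see \cite{DM}. Together with the interior $C^2$ estimate for $h_0$, this gives, for a fixed small $\vartheta$,
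\[
E(\vartheta s)\le\vartheta^{3/4}E(s)+C\min\{s\|f\|_{L^\infty},\,s^{-1}\|f\|_{L^1}\}.
\]
Since $E(r/2)\le C\|D^2h\|_{L^2}$, summing over the scales proves the claim.
\end{proof}

\section{Preliminaries for the proof of Theorem \ref{T3}}

If $p$ vanishes somewhere, then $p\equiv0$ and $D^2z\equiv0$ by Lemma \ref{local}, so $u$ has the form \eqref{1d}. In this section and the next we assume, for a contradiction, that $N=3$, $u$ is stable, $|u|<1$ and $p>0$. By Lemma \ref{local}(ii), $\Sigma\neq\emptyset$.

\subsection{Geometry of the zero set}
Let $X:=\Sigma\cap\{p\ge\e_0\}$. Decreasing $\e_0$, we may assume that $\Sigma\cap B_9(y)$ is a single, almost flat, smooth disc for every $y$ in the closure of $\Sigma\setminus X$. There we write $\nu=\nabla u/|\nabla u|$, and $\II$ for the second fundamental form. By \eqref{ez} and Lemma \ref{local}, $|\II|^2\le Cp$ and $|\dv\nabla H(\nabla z)|\le Cp$. Since $H$ is even, a graph $x_3=h(x')$ contained in $\Sigma\setminus X$ satisfies, for either orientation,
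\begin{equation}\label{graph}
|\dv D\phi(\nabla h)|\le Cp,\qquad \phi(\xi):=H(-\xi,1).
\end{equation}
If $h$ is defined in $B'_r$ and $|\nabla h|\le1$, Lemma \ref{pot} gives
\begin{equation}\label{oscil}
\osc_{B'_t}\nabla h\le C\Big(\int p\Big)^{1/2}\big((t/r)^{1/2}+(\sup p)^{1/2}\big),\qquad t\le r/2,
\end{equation}
where the integral and the supremum are taken on the graph.

Choose a maximal $1$-separated set $X_0\subset X$ and define the measures
\[
\mu:=\mathcal H^2|_{\Sigma\setminus X}+\sum_{a\in X_0}\delta_a,\qquad \kappa:=p\,\mu.
\]
Then $c\le\mu(B_3(y))\le C$ for $y\in\Sigma$. Let $D_r(y)$ be the intrinsic disc in $\Sigma$. For a small $\e_1\ll\e_0$ set
\[
\tau(y):=\sup\Big(\{1\}\cup\Big\{r: D_r(y)\cap X=\emptyset,\ \int_{D_r(y)}p\le\e_1\Big\}\Big),\qquad Z_r:=\{\tau\le r\}.
\]
The function $\tau$ is $1$-Lipschitz for the intrinsic distance. If $y\in Z_r$, then $D_{2r}(y)\subset Z_{3r}$, and
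\begin{equation}\label{mass}
\kappa(D_{2r}(y))\ge\e_1\quad\text{or}\quad \dist(D_{2r}(y),X_0)\le1 .
\end{equation}
Fix $d_0\ge2$ such that $3u^2-1\ge1/2$ at distance at least $d_0$ from $\Sigma$. For $\e_1$ small, Lemma \ref{local} gives
\begin{equation}\label{near}
\tau(y)\ge2\quad\Longrightarrow\quad p\le C\e_1<\e_0\ \text{ and }\ |\nabla z-\nabla z(y)|\le C\sqrt{\e_1}\ \text{ in }B_{d_0}(y).
\end{equation}

\begin{lem}\label{flat}
If $\e_1$ is small and $\tau(y)\ge r\ge2$, then $|\nu-\nu(y)|\le C\sqrt{\e_1}$ on $D_{r/2}(y)$.
\end{lem}

\begin{proof}
For $y'\in D_r(y)$ let $\ell(y')$ be $r$ minus the intrinsic distance from $y$. Let $s(y')$ be the largest $s\le\ell(y')$ such that $\nu$ oscillates by at most $1/10$ on $D_s(y')$. Suppose $\lambda:=\inf s/\ell<1/10$, and pick $y'$ with $s':=s(y')\le2\lambda\ell(y')$. Then $s\ge s'/4$ on $D_{2s'}(y')$. Applying \eqref{oscil} along chains of boundedly many graphs of size $cs'$, we find that $\nu$ oscillates by at most $C\sqrt{\e_1}<1/10$ on $D_{2s'}(y')$. This contradicts the definition of $s'$. So $\lambda\ge1/10$, and the same chain argument proves the claim.
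\end{proof}

Thus through $y$ there passes a graph of slope $C\sqrt{\e_1}$ over a disc of radius $r/3$. We call it a \emph{sheet}. Two distinct sheets are disjoint, so they are almost parallel if they come close compared with their size. We now fix $\e_1$ and define the $1$-Lipschitz function
\[
\sigma(x):=\inf_{y\in\Sigma}\big(\tau(y)+|x-y|\big)\ge1,\qquad x\in\R^3.
\]
On $\Sigma$ we have $\sigma\le\tau$. There are $c_0>0$ and $\sigma_0$ with the following property.

\textbf{(S)} If $\sigma=\sigma(x)\ge\sigma_0$, then $\Sigma\cap B_{c_0\sigma}(x)$ is contained in finitely many ordered sheets. These are graphs of slope at most $1/100$ over a common disc of radius $\sigma/10$, and $\int p\le\e_1$ on each. Consecutive sheets have opposite orientations.

The next lemma localizes stability to a single layer.

\begin{lem}\label{single}
Let $\Gamma\subset\Sigma$ be a graph $x_3=h(x')$ of slope at most $1/10$ over a disc $B'$, with $\sigma\ge\sigma_0$ on $\Gamma$. Evaluating $p$ and $\sigma$ on $\Gamma$, we have
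\begin{equation}\label{DS}
\int_{B'}p\,\varphi^2\le C\int_{B'}|\nabla\varphi|^2+e^{-c\sigma}\varphi^2\qquad\forall\varphi\in C^{0,1}_c(B').
\end{equation}
\end{lem}

\begin{proof}
We may assume $\nu\cdot e_3>0$ on $\Gamma$. We work in the region $|x_3-h|<c_0\sigma/2$, described locally by (S). By \eqref{near} there is $\delta=\delta(H)>0$ such that $z_3\le-2\delta$ within distance $d_0$ of the two sheets next to $\Gamma$, where these are present. Define $v:=(u_3+\delta g)_+=g(z_3+\delta)_+$ between these two sheets, and $v:=0$ beyond them.

By \eqref{eg}, $\dv(A\nabla v)\ge(3u^2-1)v$. The set $\{v>0\}$ stays at distance $d_0$ from all the other sheets. Hence \eqref{decay} gives $v\le Ce^{-c|x_3-h|}$ for $|x_3-h|\le c_0\sigma/4$.

Let $\eta:=\varphi(x')\chi(|x_3-h|/(c_0\sigma))$, where $\chi=1$ on $[0,1/8]$ and $\chi=0$ on $[1/4,\infty)$. Inserting $v\eta$ in \eqref{stab} and using \eqref{eg}, we obtain
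\[
\sqrt2\,\delta\int g^2pv\eta^2\le\int v^2\langle A\nabla\eta,\nabla\eta\rangle .
\]
By Lemma \ref{local}(i) the left side is at least $c\int_{B'}p\varphi^2$. The decay of $v$ bounds the right side as required.
\end{proof}

A logarithmic cutoff in \eqref{DS}, on a disc of radius $\sigma/10$, together with Lemma \ref{local}(i) gives
\begin{equation}\label{psmall}
p\le C/\log\sigma\qquad\text{on }\Sigma\cap\{\sigma\ge\sigma_0\}.
\end{equation}
If $\tau\equiv\infty$, the same proof works with any large constant in place of $\sigma$, and gives $p=0$. Hence $\sigma$ is finite, and $Z_r\ne\emptyset$ for some $r$.

\subsection{Growth of the curvature}
Given a finite nonempty set $S\subset\Sigma$, we put
\[
m(R):=\kappa\big(Z_R\cap N_R(S)\big),\qquad R\ge1.
\]

\begin{lem}\label{GB}
For $t\ge1$ we have $\mu(Z_t\cap N_t(S))\le Ct^2m(Ct)$.
\end{lem}

\begin{proof}
The atoms contribute at most $m(t)/\e_0$. Let $E:=(Z_t\cap N_t(S))\setminus X$. Among the points $y\in E$ with $D_{2t}(y)\cap X=\emptyset$, choose a maximal set $Y_1$ with mutual intrinsic distances at least $4t$. Let $Y_2$ be a maximal $1$-separated subset of $X\cap\overline{\Sigma\setminus X}\cap N_{20t}(S)$. By the definitions of $\tau$ and $X_0$, the set $Y:=Y_1\cup Y_2$ has at most $Cm(Ct)$ points.

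Each point of $E$ is joined to $Y$ by a shortest path of length at most $4t$. Such a path ends within length $2$ after it first meets $X$, so it is a geodesic in the smooth part of $\Sigma$. The Gauss curvature $K$ satisfies $|K|\le Cp$ there, so $\int|K|\le Cm(Ct)$ over the union of these geodesics.

In polar coordinates about the points of $Y$, the area element satisfies $J''=-KJ$, and hence $J(s)\le s(1+\int_0^s|K|J)$. Integrating, we get $\mathcal H^2(E)\le8t^2(2\pi\#Y+\int|K|)$.
\end{proof}

\begin{prop}\label{growth}
There is $\alpha\in(0,1)$ such that, if $S\subset Z_r$ is finite and $r$-separated, then
\[
m(R)\ge c\,(R/r)^\alpha\,\#S\qquad\text{for all }R\ge3r.
\]
\end{prop}

\begin{proof}
By \eqref{mass}, $m(3r)\ge c\,\#S$. It therefore suffices to show that, for $R\geq 3r$ and large $L$,
\begin{equation}\label{doubling}
m(R)\le\frac{C}{\log L}\,m(CLR).
\end{equation}

\emph{Step 1: the test function.} Let $\Theta:\R^3\to\R^3$ be smooth, zero on $\{H\le1/2\}$ and the identity on $\{H\ge3/4\}$. Then $\beta:=|\nabla(\Theta(\nabla z))|$ is bounded and continuous, and $\beta\le C|D^2z|$. Let $\mathcal K:=Z_R\cap N_R(S)$. For a path $\Gamma$ in $\R^3$ from $\mathcal K$ to $x$, let $\ell$ be its length and $a:=\int_\Gamma\beta$. For a small $\e>0$ define
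\[
\varphi(x):=\sup_\Gamma\, e^{-\e a}\min\Big\{1,\frac{\log(LR/\ell)}{\log L}\Big\}_+,\qquad
\omega_t(x):=\sup_{\Gamma:\ \ell\le t}e^{-\e a},
\]
with $\sup\emptyset=0$. The function $\varphi$ is Lipschitz, has compact support, and $\varphi\ge c$ on $N_1(\mathcal K)$. Extending almost optimal paths by short segments, we see that
\[
|\nabla\varphi|^2\le C\e^2|D^2z|^2\varphi^2+\frac{C}{\log^2L}\sum_t\frac{\omega_t^2}{t^2}\qquad\text{a.e.},
\]
where $t$ runs over $R,2R,4R,\dots$ up to $2LR$. We fix $\e$ so small that the first term is absorbed in \eqref{poinc}. Then
\[
m(R)\le C\int g^3p\varphi^2\le\frac{C}{\log^2L}\sum_t t^{-2}\int g^2\omega_t^2 .
\]
So \eqref{doubling} follows if $\int g^2\omega_t^2\le Ct^2m(Ct)$ for $t\ge R$.

\emph{Step 2: reduction to $\Sigma$.} Put $T:=5t$. Extend a path ending at $x$ to a nearest point of $\Sigma$, and from there by at most $3$. Since $\beta$ is bounded and $\e$ is small, Lemma \ref{local}(ii) gives
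\[
g^2\omega_t^2(x)\le C\int e^{-c|x-y|}\omega_T^2(y)\,d\mu(y).
\]
Hence $\int g^2\omega_t^2\le C\int\omega_T^2\,d\mu$. Let $C_1$ be a large constant. By Lemma \ref{GB}, the set $Z_{C_1T}$ contributes at most $CT^2m(CT)$ to the last integral.

\emph{Step 3: the flat sheets.} Cover the support of $\omega_T$ by balls $B_T(x_i)$ with $T$-separated centres. Paths of length at most $T$ ending in $B_T(x_i)$ stay in $B_{2T}(x_i)$. Consider the sheets through the points of $B_{100T}(x_i)$ where $\tau>C_1T$. For $C_1$ large, they are almost parallel graphs that cut a cylinder of radius $10T$ about $x_i$ into layers. Call a layer \emph{marked} if
\begin{itemize}
\item[(a)] it contains a point of $\mathcal K\cap B_{2T}(x_i)$, or
\item[(b)] it lies between two sheets that meet $B_{2T}(x_i)$ and have the same orientation.
\end{itemize}
By \eqref{mass} and \eqref{near}, a layer of type (a) contains a subset of $Z_{3R}\cap B_{100T}(x_i)$ of $\kappa$-measure at least $\e_1$. In a layer of type (b) every vertical line meets $\Sigma$, necessarily at a point of $Z_{C_1T}$. So it contains a subset of $Z_{C_1T}\cap B_{100T}(x_i)$ of $\mu$-measure at least $cT^2$. If $n_i$ is the number of marked layers, Lemma \ref{GB} thus gives $\sum_in_i\le Cm(CT)$.

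A path in $B_{2T}(x_i)$ that crosses an unmarked layer joins two sheets of opposite orientation, so the crossing adds at least $c$ to $a$. The paths start in marked layers. Hence $\omega_T\le e^{-c\e j}$ in $B_T(x_i)$ on a sheet separated from the nearest marked layer by $j$ unmarked ones. For each $j$ there are at most $2n_i$ such sheets. They contribute at most $CT^2n_i$ in total, and the proof is complete.
\end{proof}

\subsection{A Liouville theorem on limit surfaces}
On an oriented surface, $D^2H(\nu)$ is a positive definite form on the tangent plane. Let $G$ be the Riemannian metric dual to it, which is uniformly equivalent to the induced metric. Set
\[
\cL f:=\dv(D^2H(\nu)\nabla f).
\]
The operator $\cL$ differs from $\Delta_G$ by a drift of size $C|\II|$. The Gauss curvature $K_G$ of $G$ satisfies $|K_G|\le C(|\II|^2+|\nabla\II|)$.

The surface is \emph{$H$-minimal} if its local graphs solve $\dv D\phi(\nabla h)=0$. Its Jacobi equation is then $\cL w+Vw=0$, where $V=\operatorname{tr}(D^2H(\nu)\II^2)\ge c|\II|^2$, see \cite[Appendix A]{CL}. On a graph, this equation says that $w/(\nu\cdot e_3)$ solves the linearized graph equation.

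Given a positive function $\rho$ on the surface, we write $d_*$ for the distance of the metric $\rho^{-2}G$, and $\cB_k(y)$ for its balls. We call $(M,\rho)$ a \emph{limit surface} with constant $C_0$ if $M$ is a connected immersed $H$-minimal surface, $\rho>0$ is $1$-Lipschitz for $G$, the distance $d_*$ is complete, and the following hold.
\begin{itemize}
\item[(M1)] $\rho|\II|\le C_0$.
\item[(M2)] From each point there starts a $G$-geodesic along which $\rho$ decreases with unit speed. It continues until $\rho\to0$, or until it reaches a point $a$ with $\sup_{\cB_1(a)}\rho|\II|\ge1/C_0$.
\item[(M3)] If two parts of $M$ are graphs over the same disc, their difference does not change sign.
\end{itemize}

\begin{lem}\label{liouville}
Given $s\in(0,1)$ and $C_0$, there is $\gamma\in(0,1)$ with the following property. No limit surface with constant $C_0$ carries positive functions $f$ and $w$ such that
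\[
\cL f=0,\qquad \cL w+Vw=0,\qquad \inf_M f\,(w\rho^\gamma)^s>0.
\]
\end{lem}

\begin{proof}
Suppose that such surfaces exist along a sequence $\gamma\to0$. We pass to subsequences without comment, and let the constants depend on $s$ and $C_0$. The function $\Xi:=s^{-1}\log f+\log w$ satisfies
\begin{equation}\label{Xi}
\cL\Xi\le-V-c|\nabla\Xi|^2,
\end{equation}
and $\Xi+\gamma\log\rho$ is bounded below. Define the bounded function
\[
\delta(y):=\sup_{y'\in M}\rho(y')|\II(y')|\,e^{-d_*(y,y')/2}.
\]
It satisfies $\delta(y')\le e^{d_*(y,y')/2}\delta(y)$. Interior estimates give $\rho|\II|+\rho^2|\nabla\II|\le C\delta$. After rescaling and adding a constant to $\Xi$, we find $o\in M$ with $\rho(o)=1$ and
\begin{equation}\label{touch}
F:=\Xi+\gamma\log\rho\ge\gamma\sqrt\delta\ \text{ on }M,\qquad F(o)\le\lambda:=\gamma\sqrt{\delta(o)}+\gamma^2 .
\end{equation}
Balls $\cB_k$ are centred at $o$.

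\emph{Step 1: $\delta(o)\to0$.} On $\cB_k$ the function $\Xi+k\gamma$ is a nonnegative supersolution, and its value at $o$ is at most $C_k\gamma$. The weak Harnack inequality and \eqref{Xi} give $\int_{\cB_{k-1}}|\II|^2\le C_k\gamma$. So $\II\to0$ uniformly on each $\cB_k$, and (M1) gives $\delta(o)\to0$. In particular $\lambda/\gamma\to0$.

The pointed surfaces converge to a surface $M_\infty$ with an immersion $x$ into a plane, and $\rho\to\rho_\infty$. We use linear coordinates in which the limit of $G$ is Euclidean, so that the limit of $\cL$ is $\Delta$.

\emph{Step 2: on each $\cB_k$, for small $\gamma$,}
\begin{equation}\label{lap}
\cL\log\rho\le C\delta\rho^{-2}\quad\text{in the sense of distributions.}
\end{equation}
Follow the geodesic of (M2) from $y\in\cB_k$. At the point where $\rho=t$ we have $\delta\le\delta(y)(\rho(y)/t)^{1/2}$. So the geodesic can be followed to a point $a$ where $\rho=t_0$, for any $t_0\in(C\delta(y)^2\rho(y),\rho(y))$. The function $t_0+\dist_G(a,\cdot)$ touches $\rho$ from above at $y$. The second variation formula with a linear test field gives, at $y$ and in the barrier sense,
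\[
\Delta_G\rho\le\frac1{\rho-t_0}+\int_{t_0}^{\rho}\Big(\frac{t-t_0}{\rho-t_0}\Big)^2|K_G|\,dt .
\]
Here $|K_G|\le C\delta(y)\rho(y)^{1/2}t^{-5/2}$. Taking $t_0$ as small as allowed, we get $\Delta_G\rho\le(1+C\delta)/\rho$. Since $|\nabla\rho|_G=1$ and the drift is at most $C\delta/\rho$, \eqref{lap} follows.

\emph{Step 3: the limit.} Let $\mathfrak m:=C\delta\rho^{-2}-\cL\log\rho\ge0$. On $\cB_k$,
\[
-\cL F\ge c|\nabla\Xi|^2+\gamma\mathfrak m-C_k\gamma\delta(o),\qquad\text{and}\qquad\gamma\delta(o)/\lambda\to0 .
\]
By \eqref{touch} and the weak Harnack inequality, $F/\lambda$ converges in $L^1_{loc}$ to a nonnegative superharmonic function $F_\infty$, and the measures $\cL F/\lambda$ are locally bounded. Since $\gamma/\lambda\to\infty$, we get $\mathfrak m\to0$. Thus $\log\rho_\infty$ is harmonic, and $|\nabla\rho_\infty|=1$ by (M2). Moreover $\Xi/\gamma\to-\log\rho_\infty$ in $L^1_{loc}$, so lower semicontinuity gives
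\begin{equation}\label{margin}
-\Delta F_\infty\ge c\,(\lim\gamma^2/\lambda)\,\rho_\infty^{-2}.
\end{equation}
Locally $\rho_\infty$ is the modulus of a holomorphic function whose derivative has modulus $1$. After a translation, therefore, $\rho_\infty=|x|$. By completeness, $x:M_\infty\to\mathbb C\setminus\{0\}$ is a covering, so $M_\infty$ is parabolic and $F_\infty$ is a constant.

Now \eqref{margin} gives $\gamma^2/\lambda\to0$. In particular $\delta(o)>0$, and \eqref{touch} yields
\begin{equation}\label{bdd}
\limsup\ \sup_{\cB_k}\delta/\delta(o)\le F_\infty^2\qquad\text{for every }k.
\end{equation}

\emph{Step 4: conclusion.} Write $M$ as a multivalued graph $h$ over its tangent plane at $o$, defined on larger and larger compact subsets of the universal cover of $\mathbb C\setminus\{0\}$. By \eqref{bdd}, $h/\delta(o)$ converges smoothly to a harmonic function $h_\infty$ with $|D^2h_\infty|\le C/|x|$.

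In the variable $\xi=\log x$, (M3) and the strong maximum principle show that $h_\infty(\xi+2\pi i)-h_\infty(\xi)$ does not change sign. This function is harmonic in the whole plane, so it is constant. Hence $\partial_xh_\infty$ is single valued and holomorphic in $\mathbb C\setminus\{0\}$, with derivative $O(1/|x|)$. This derivative is a multiple of $1/x$ and has no residue, so it vanishes.

Therefore $\rho|\II|/\delta(o)\to0$ on each $\cB_k$. The supremum defining $\delta(o)$ is then almost attained at points whose distance from $o$ tends to infinity. On a shortest path to such a point, at distance $k$ from $o$, we have $\liminf\delta/\delta(o)\ge e^{k/2}$. For large $k$ this contradicts \eqref{bdd}.
\end{proof}

\subsection{Close layers}
For $y\in\Sigma\setminus X$ define the gap
\[
w(y):=\inf\{t>0:\ y+t\nu(y)\in\Sigma\}\in[1,\infty].
\]
Let $n$ be a large parameter. The \emph{thin} set is the open subset
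\[
\Omega_0:=\{y\in\Sigma:\ \sigma(y)>n,\ w(y)<\sigma(y)/n\}
\]
of $\Sigma$. The other points of $\Sigma$ are \emph{thick}. With $d$ the length distance of $G$ in $\Omega_0$, set
\[
\rho(y):=\min\Big\{d(y,\partial\Omega_0),\ \inf\big\{d(y,a)+2d(a,a'):\ |\nu(a)-\nu(a')|\ge\tfrac1{100}\big\}\Big\}.
\]
This function is $1$-Lipschitz for $d$, and $|\nu-\nu(y)|<1/100$ within distance $\rho(y)/2$ of $y$. We define $d_*$ and $\cB_k$ from $\rho$ as before. For a small $\theta>0$, depending only on $H$, we put
\begin{gather*}
\Omega:=\{y\in\Omega_0:\ \theta\sigma<\rho<\infty\},\qquad
\mathcal C:=\{y\in\Omega:\ d_*(y,\partial\Omega)\le2\},\\
\mathcal E:=\mathcal C\cup(\Sigma\setminus\Omega_0)\cup\{\rho\le\theta\sigma\}.
\end{gather*}
In the next lemma $o(1)$ denotes quantities tending to $0$, uniformly, as $n\to\infty$.

\begin{lem}\label{thin}
There is $c_1>0$ such that the following holds for large $n$. Let $y\in\overline\Omega$ and $r:=c_1\rho(y)$. Then a neighbourhood of $y$ in $\Omega_0$ is a graph $h$ of slope at most $1/50$ over the disc $B'_{4r}$ of the tangent plane, and $\int p\le C$ on its part over $B'_{2r}$. Moreover, over $B'_r$,
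\[
w=(1+o(1))(\nu\cdot e_3)\,v_0,
\]
where $v_0>0$ solves $\dv(a\nabla v_0)=0$ in $B'_{2r}$ and $a=D^2\phi(\nabla h)+o(1)$. Finally, $\rho\le C\tau$ on $\Omega_0$.
\end{lem}

\begin{proof}
The graph exists by the definition of $\rho$, and $r\ge c_1\theta n$. At a thin point, consider its sheet and the next one in the direction of $\nu$. They are disjoint and at distance less than $\sigma/n$. By \eqref{oscil} and \eqref{psmall}, their normals oscillate by $o(1)$ at scale $\sigma/\sqrt n$. So their tangent planes differ by $o(1)$. It follows that the next zeros of $u$ above the graph form a graph $h+v$ over $B'_{4r}$, with
\[
\nabla v=o(1),\qquad w=(1+o(1))(\nu\cdot e_3)v.
\]
Let $p$ and $\tilde p$ denote the values of $p$ on the two graphs.

On the vertical segment between the graphs, $z_3$ passes from a value at least $c$ to a value at most $-c$. By Lemma \ref{local}(i), $p\ge cv^{-2}$ somewhere on the segment, and hence $p,\tilde p\ge e^{-Cv}$. Since $\sigma\ge cnv$ on both graphs, the last term of \eqref{DS} can be absorbed for large $n$. Logarithmic cutoffs then give
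\begin{equation}\label{cap}
\int_{B'_t(x')}(p+\tilde p)\le\frac{C}{\log(2r/t)},\qquad x'\in B'_{2r},\quad t\le r .
\end{equation}
If $\rho(y)/\tau(y)$ were very large, \eqref{cap} would give $\int_{D_{2\tau(y)}(y)}p<\e_1$, which is false. The same argument applies, with any large $r$, if $\rho(y)=\infty$. Where $\rho\le\theta\sigma$ the bound $\rho\le C\tau$ is trivial.

By \eqref{graph}, $|\dv(a\nabla v)|\le C(p+\tilde p)$, with $a:=\int_0^1D^2\phi(\nabla h+t\nabla v)\,dt$. Let $v_0$ solve the homogeneous equation in $B'_{2r}$, with the boundary values of $v$. The logarithmic bound for the planar Green function, \eqref{cap} and $p,\tilde p\le1$ give $|v-v_0|\le C\log\log r$. On the other hand $\int_{B'_r}e^{-Cv}\le C$, so $\sup_{B'_r}v\ge c\log r$. Harnack's inequality for $v_0$ now gives $v=(1+o(1))v_0$ in $B'_r$.
\end{proof}

In particular, $w$ changes by a bounded factor along paths in $\overline\Omega$ of $d_*$-length at most $1$.

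\begin{lem}\label{thick}
Fix a large $n$. With constants depending on $n$, we have $w\ge c\sigma$ on $\mathcal C$. Moreover, if $\mathcal E_t:=\mathcal E\cap\{t/2\le\sigma<t\}$, then
\[
\kappa(\mathcal E_t\cap B_{2t}(x))+t^{-2}\mu(\mathcal E_t\cap B_{2t}(x))\le C\qquad\text{for all }x\in\R^3,\ t\ge2 .
\]
\end{lem}

\begin{proof}
Both claims are trivial where $\sigma$ is bounded in terms of $n$. So let $y\in\mathcal E$ with $\sigma=\sigma(y)$ large. By Lemma \ref{flat}, at a thin point where $\rho\le\theta\sigma$, the minimum defining $\rho$ is the distance from $\partial\Omega_0$. Hence there is a thick point $y'\in D_{C\theta\sigma}(y)$. For $\theta$ small it lies in $B_{c_0\sigma/10}(y)$, on the sheet of $y$. It satisfies $w(y')\ge\sigma/(2n)$.

Suppose that this sheet is followed, in the direction of $\nu$, by another of the sheets in (S). Let $v>0$ be their vertical separation. As in the previous proof, $v$ solves a uniformly elliptic equation whose right side is bounded in $L^1\cap L^\infty$. So $\sup v\le C\inf v+C\log\sigma$ on the disc of radius $\sigma/20$, and thus $v\ge c\sigma/n$ on all of it.

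Consequently every sheet carrying a point of $\mathcal E$ borders a gap of height at least $c\sigma/n$ on the side of $\nu$. This gives $w\ge c\sigma$ at $y$. It also shows that at most $Cn$ such sheets meet a ball of radius $c_0\sigma/10$. Each has area at most $C\sigma^2$ and $\kappa$-measure at most $\e_1$.
\end{proof}

We fix $s:=\alpha/4$. For a finite nonempty set $S\subset\Sigma$, $R\ge1$ and $\gamma\in(0,1)$, we define on $\overline\Omega$
\begin{equation}\label{psi}
\psi:=C_2\Big(\frac Rw\Big)^s\Big(\frac R\rho\Big)^{s\gamma}\Big(1+\frac{\rho+\dist(\cdot,S)}R\Big)^{-1/n},
\end{equation}
where $C_2>0$ will be chosen later. We can now prove the minimum principle.

\begin{lem}\label{minp}
There are $\gamma\in(0,1)$ and a large $n$ such that the following holds for all $S$, $R$ and $C_2$. If $\cB_n(y)\subset\Omega$, and $f>0$ satisfies $|\cL f|\le f/(n\rho^2)$ in $\cB_n(y)$, then $f/\psi$ does not attain its minimum over $\cB_n(y)$ at $y$.
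\end{lem}

\begin{proof}
Fix $\gamma$, and suppose that there are counterexamples $y_n,f_n$ with $n\to\infty$. Rescale $\Sigma$ about $y_n$ by the factor $1/\rho(y_n)$, noting that $\rho(y_n)\ge\theta n$.

On the graphs of Lemma \ref{thin} we have $\int p\le C$, and $\sup p\to0$ by \eqref{psmall}. By \eqref{oscil} and \eqref{graph}, the rescaled graphs subconverge in $C^1$ to smooth $H$-minimal graphs with uniform interior estimates. Patching them together, we obtain a pointed limit $(M,\rho)$, complete for $d_*$, that satisfies (M1). Property (M3) holds because $\Omega_0$ is embedded.

Before passing to the limit, $\rho$ decreases with unit speed along a shortest path that realizes its definition. This path tends to $\partial\Omega_0$, where $\rho\to0$, or it ends at a point $a$ with $\rho(a)=2d(a,a')$. In the second case $d_*(a,a')\le\log2$ and $|\nu(a)-\nu(a')|\ge1/100$. This gives (M2) in the limit. So $(M,\rho)$ is a limit surface, with a constant $C_0$ depending only on $H$.

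By Lemma \ref{thin}, $w/w(y_n)$ converges locally uniformly to a positive Jacobi field $w_\infty$. By Harnack's inequality, $f_n/f_n(y_n)$ converges to a positive solution $f_\infty$ of $\cL f_\infty=0$. The last factor in \eqref{psi}, divided by its value at $y_n$, tends to $1$. Hence $f_\infty(w_\infty\rho^\gamma)^s\ge1$ on $M$. This is impossible if $\gamma$ is the exponent given by Lemma \ref{liouville}.
\end{proof}

From now on $\gamma$ and $n$ are fixed. Constants may depend on them, but never on $S$ or $R$.

\begin{prop}\label{flux}
There is $C_*\geq2$ with the following property. For every finite nonempty $S\subset\Sigma$ and every $R\ge1$ there are $t$-separated sets
\[
S_t\subset Z_t\cap N_{\ell_t}(S),\qquad \ell_t:=C_*R\,(C_*R/t)^{C_*},
\]
indexed by the powers of two $t\in[2,C_*R]$, such that
\[
m(R)\le C_*\sum_t(R/t)^{2s}\,\#S_t .
\]
\end{prop}

\begin{proof}
The set $U:=\Omega\cap\{\psi>1\}$ is relatively compact in $\Omega_0$, because $w$ and $\rho$ are bounded below on $\Omega$. Let $f_0\in H^1_0(U)$ be the nonnegative solution of
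\[
-\cL f_0+\frac{f_0}{n\rho^2}=\frac{\psi}{\rho^2}\,\mathbf 1_{\mathcal C}\qquad\text{in }U .
\]
Testing with $\min\{f_0/\e,1\}$ and letting $\e\to0$ gives
\begin{equation}\label{L1}
\int_U\frac{f_0}{\rho^2}\le n\int_{\mathcal C\cap U}\frac\psi{\rho^2}.
\end{equation}

\emph{Step 1: a lower bound for $f_0$.} Put $f:=1+f_0$ and $U':=\{y\in U: d_*(y,\partial U)\ge1\}$. We claim that $f\ge c\psi$ on $U'$, with $c$ independent of $C_2$.

First let $y\in U'$ satisfy $d_*(y,\partial U)\le n+3$, and follow a shortest path from $y$ to $\partial U$. If $\psi=1$ at the endpoint, then $\psi(y)\le C\le Cf(y)$. Otherwise the endpoint lies on $\partial\Omega$. If $y_1$ is the point of the path at distance $1$ from it, then $\cB_1(y_1)\subset\mathcal C\cap U$. The source term forces $f\ge c\psi$ on $\cB_{1/2}(y_1)$. Since $\cL f\le f/(n\rho^2)$, the weak Harnack inequality carries this bound along the path to $y$.

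Next, if $d_*(y,\partial U)>n+3$, then $\cB_n(y)\subset U'\setminus\mathcal C$, and $|\cL f|\le f/(n\rho^2)$ there. By Lemma \ref{minp}, the minimum of $f/\psi$ over the compact set $U'$ is not attained at such a point. The claim follows.

\emph{Step 2: the thin part.} Let $y\in Z_R\cap N_R(S)\setminus\mathcal E$. By Lemma \ref{thin}, $y\in\Omega$ and $\rho(y)\le CR$. Also $w(y)\le\sigma(y)\le R$. Thus $\psi\ge cC_2$ on $\cB_2(y)\subset\Omega$. We choose $C_2$ so large that $\cB_1(y)\subset U'$ and, by Step 1, $f_0\ge1$ on $\cB_1(y)$.

Cover the set of these points $y$, with bounded overlap, by balls $\cB_c(y)$ of a small fixed radius. On each we have $\int p\le C\le C\int\rho^{-2}$ by Lemma \ref{thin}. By \eqref{L1},
\begin{equation}\label{two}
m(R)\le C\int_{\mathcal C\cap U}\frac\psi{\rho^2}+\kappa\big(\mathcal E\cap Z_R\cap N_R(S)\big).
\end{equation}

\emph{Step 3: the remaining terms.} On $\mathcal C\cap\mathcal E_t$ we have $w\ge ct$ and $\rho\ge ct$. So
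\[
\psi\le C(R/t)^{s(1+\gamma)}\big(1+\dist(\cdot,S)/R\big)^{-1/n}.
\]
At points of $U$ this forces $t\le CR$, $\psi\le C(R/t)^{2s}$ and $\dist(\cdot,S)\le CR(CR/t)^{2n}$. On $Z_R$ we have $\sigma\le R$, so only $t\le2R$ occurs in the last term of \eqref{two}.

Every point of $\mathcal E_t$ is within distance $t$ of $Z_t$. Let $S_t$ be a maximal $t$-separated subset of $Z_t\cap N_{\ell_t}(S)$. For $C_*$ large, the balls of radius $2t$ about $S_t$ cover the part of $\mathcal E_t$ that occurs in \eqref{two}. Lemma \ref{thick} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{T3}}

We first combine the two propositions.

\begin{lem}\label{step}
There is $\Lambda>1$ with the following property. If $S\subset Z_r$ is finite, nonempty and $r$-separated, there are $r'\in[1,\Lambda r]$ and a finite $r'$-separated set $S'\subset Z_{r'}$ such that
\[
\frac{\#S'}{(r')^{3s}}\ge2\,\frac{\#S}{r^{3s}},\qquad S'\subset N_\ell(S),\quad \ell:=\Lambda r\,(\Lambda r/r')^{\Lambda}.
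\]
\end{lem}

\begin{proof}
For $R\ge3r$, Propositions \ref{growth} and \ref{flux} give
\[
c(R/r)^{4s}\,\#S\le\sum_t(t/R)^s\,(R/t)^{3s}\,\#S_t .
\]
Since $\sum_t(t/R)^s\le C$, some $t$ satisfies $t^{-3s}\#S_t\ge c(R/r)^sr^{-3s}\#S$. Choose the ratio $R/r$ so that $c(R/r)^s\ge2$, and take $r'=t$ and $S'=S_t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We start from a single point of some nonempty $Z_{r_0}$ and iterate Lemma \ref{step}. This gives sets $S^i$ and scales $r_i=e^{h_i}$, with $0\le h_{i+1}\le h_i+\log\Lambda$.

The sequence $a_j:=\sup_i(h_{i+j}-h_i)$ is finite and subadditive. It is nonnegative, because $h_i$ is bounded below. So $\lambda:=\lim a_j/j=\inf a_j/j\ge0$, and $a_k\le\lambda k+o(j)$ uniformly for $0\le k\le j$ as $j\to\infty$.

For large $j$ choose $i$ with $h_{i+j}-h_i\ge\lambda j-1$. Then, for $i\le k\le l\le i+j$,
\begin{equation}\label{window}
h_l-h_k\ge\lambda j-1-a_{k-i}-a_{i+j-l}\ge-o(j).
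\end{equation}
So in this range $r_k/r_{k+1}\le e^{o(j)}$ and $r_k\le e^{o(j)}r_{i+j}$. Each of the $j$ steps from $S^i$ to $S^{i+j}$ therefore moves by at most $e^{o(j)}r_{i+j}$. Hence $S^{i+j}$ lies within distance $e^{o(j)}r_{i+j}$ of $S^i$. Since $S^{i+j}$ is $r_{i+j}$-separated, comparing volumes gives
\[
\#S^{i+j}\le e^{o(j)}\,\#S^i.
\]
On the other hand, Lemma \ref{step} and \eqref{window} give
\[
\#S^{i+j}\ge2^je^{3s(h_{i+j}-h_i)}\,\#S^i\ge2^je^{-o(j)}\,\#S^i.
\]
For large $j$ this is a contradiction. Hence $u\equiv\pm1$ or $p\equiv0$, and in the second case $u$ has the form \eqref{1d}.
\end{proof}

\section{Proof of Theorem \ref{T4}}\label{s5}

Let $u$ be as in Theorem \ref{T4}. It is smooth, since it has no critical points. We denote by $\underline u<\overline u$ its limits as $x_4\to-\infty$ and $x_4\to+\infty$. The first lemma is standard, compare \cite{AC,SV}.

\begin{lem}\label{limits}
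The functions $\underline u$ and $\overline u$ are stable solutions of \eqref{eq} in $\R^3$, for the norm $H(\cdot,0)$.
\end{lem}

\begin{proof}
The translates of $u$ converge in $C^1_{loc}$, so the limits are solutions. Since $u_4>0$ solves the linearized equation, $u$ is stable. Insert $\varphi(x_1,x_2,x_3)\chi(x_4-t)$ in \eqref{stab} and let $t\to+\infty$. The matrices $A$ converge where $\nabla\overline u\ne0$. Elsewhere we bound them from above by a fixed multiple of the identity. Finally, we take $\int\chi^2=1$ and let $\int(\chi')^2\to0$. The same argument applies to $\underline u$.
\end{proof}

\begin{lem}\label{half}
We have $\overline u\equiv1$ and $\underline u\equiv-1$.
\end{lem}

\begin{proof}
By the symmetry $u(x)\mapsto-u(-x)$, it suffices to treat $\overline u$. Suppose $\overline u\not\equiv1$. By Theorem \ref{T3} and Lemma \ref{limits}, after a translation $\overline u=q(\xi\cdot x)$, with $H(\xi)=1$ and $\xi\cdot e_4=0$. Moreover $\underline u$ is either $-1$ or a translate of $\overline u$.

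A linear change of variables preserves the class of equations. So we may assume that $\xi=e_1$, $D^2\Phi(e_1)=I$, and that $u$ is still increasing in $x_4$. Then $D\Phi(e_1)=e_1$. Write $x=(x_1,y)$, with $y=(y',x_4)\in\R^2\times\R$, and set
\[
b:=x_1-z>0.
\]
Then $b\to0$ as $x_4\to+\infty$, while $b$ tends to a constant in $(0,\infty]$ as $x_4\to-\infty$.

The vector field $T:=u_1D\Phi(\nabla u)-(\Phi(\nabla u)+g^2/2)e_1$ is divergence free, since $g^2/2=(1-u^2)^2/4$. Expanding about $\nabla z=e_1$, we find
\[
T=g^2\Big(z_1D\Phi(\nabla z)-\big(\Phi(\nabla z)+\tfrac12\big)e_1\Big)=-g^2\big(\nabla b+O(|\nabla b|^2)\big).
\]
Since $b>0$ and $\nabla b$ is uniformly H\"older continuous, $|\nabla b|$ is as small as we wish on $\{b<\e\}$ when $\e$ is small. On this set $g\le Ce^{-|x_1|}$. Define the bounded functions
\[
E(y):=\int_\R\mathbf 1_{\{b<\e\}}\,g^2|\nabla b|^2\,dx_1,\qquad
F(y):=\int_\R\int_{\min\{b,\e\}}^\e(\e-t)\,q'(x_1-t)^2\,dt\,dx_1 .
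\]
Then $\nabla F=-\int(\e-b)_+g^2\nabla_yb\,dx_1$, and so $|\nabla F|^2\le CE$.

We test $\dv T=0$ with $(\e-b)_+\eta(y)$, where $\eta=\langle y\rangle^{-1}e^{-\langle y\rangle/L}$, $\langle y\rangle=(1+|y|^2)^{1/2}$ and $L\ge1$. This gives
\[
\frac12\int E\eta\le\int F\Delta\eta+C\e\int E|\nabla\eta| .
\]
We have $|\nabla\eta|\le2\eta$, and $\int_{\R^3}|\Delta\eta|\le C$ uniformly in $L$. Fixing $\e$ small and letting $L\to\infty$, we obtain $\int|\nabla F|^2\langle y\rangle^{-1}<\infty$. Hence
\begin{equation}\label{sum}
\sum_{k\geq1}e_k<\infty,\qquad e_k:=2^{-k}\int_{|y|<2^{k+2}}|\nabla F|^2 .
\end{equation}

As $x_4\to\pm\infty$, $F$ tends to constants $F_+>F_-$, uniformly for $|y'|\le1$. Let $R=2^k$. For fixed $x_4$, the means of $F$ over $B'_1$ and $B'_R$ differ by at most $C\big(k\int_{B'_R}|\nabla F|^2dy'\big)^{1/2}$. We average this bound over $x_4\in[R,2R]$ and over $x_4\in[-2R,-R]$, and apply Poincar\'e's inequality in $B'_R\times(-2R,2R)$. For large $k$ we get
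\[
(F_+-F_-)^2\le Ck\,e_k .
\]
This contradicts \eqref{sum}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
We use \cite[Theorem 1.1]{CLL}. It states that, for an even, uniformly elliptic norm of class $C^{4,\alpha}$, a $C^2$ solution of \eqref{eq} in $\R^4$ is one-dimensional if $u_4>0$ and $u\to\pm1$ pointwise as $x_4\to\pm\infty$. By Lemma \ref{half} these hypotheses hold. The profile is an increasing solution of the associated ordinary differential equation joining $-1$ to $1$, so $u$ has the form \eqref{1d}.
\end{proof}

\end{document}
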